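\documentclass[10pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ceq}{\coloneqq}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}

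\begin{document}
\title{Quantum K-theory and irrationality of linear sections of Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no smooth index-one linear section of $\Gr(2,2d)$, $d\ge3$, is ruled. This completes the solution of the rationality problem for smooth linear sections of Grassmannians of lines, and implies that the general Pfaffian hypersurface of degree $d$ in $\PP^{2d-2}$ is irrational. The proof combines the blow-up formula for quantum cohomology with a constraint on blow-up centres of arbitrary dimension, which comes from the integrality of quantum K-theory at roots of unity.
\end{abstract}
\maketitle

\section{Introduction}

In~\cite{BCV1,BCV2}, Bolognesi, Ciliberto and Verra studied the Fano varieties of index one cut out on $\Gr(2,N)$ by $N-1$ hyperplanes. They showed that the general one is rational when $N$ is odd, and birational to a Pfaffian hypersurface when $N$ is even. We settle the even case, for every smooth section.

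\begin{theorem}\label{thm:main}
Let $d\ge3$ and let $X\subset\Gr(2,2d)$ be a smooth linear section of codimension $2d-1$. Then $X$ is not ruled. In particular, $X$ is irrational.
\end{theorem}

For $d=3$ this is the Fano threefold $V_{14}$. In general $X$ has dimension $2d-3$, so a weak factorization of a birational map may involve arbitrary centres of dimension $w=2d-5$. There is no classification of such centres to appeal to. We replace it by the following criterion.

Let $Z$ be a smooth projective variety. At the generic point of the space of Hodge classes, quantum multiplication makes these classes a finite algebra $A_Z$ over an algebraically closed differential field $K_Z$. A \emph{block} of $Z$ is a local factor $(A,\fm)$ of $A_Z$; we write $e$ for its idempotent. As recalled in Section~\ref{sec:blocks}, it comes with a free $K_Z[[z]]$-module $\cH$ such that $\cH/z\cH=A$. This module has a flat connection $\nabla$ in the parameters and in $z$, normalized to have nilpotent polar parts. A section is \emph{horizontal} if it is flat in the parameter directions.

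For $w\ge1$, we call a block \emph{anomalous of level $w$} if it satisfies the following three conditions.
\begin{enumerate}
\item[(A1)] $e\star H^{i,j}(Z)\ne0$ for some $i,j$ with $i-j=w$.
\item[(A2)] $\fm^w\ne0$.
\item[(A3)] Over some differential field $\Omega\supset K_Z$, the space $\cH\otimes\Omega((z))$ has a horizontal basis whose $\CC$-span $\cS$ is stable under $\nabla_{z\partial_z}$, with no eigenvalue in $\frac w2+\ZZ$ other than possibly $\frac w2$. Moreover, there are $\ell\in\Omega$, $\rho\in\Omega^\times$ and $b\in A\otimes\Omega$, with $d\rho=\alpha\rho\,d\ell$ for some $\alpha\in\QQ^\times$, such that:
\begin{enumerate}
\item[(a)] each $s$ in the generalized eigenspace $\cS_{w/2}$ is regular at $z=0$, with $s(0)=f_s(\ell)\,b$. Here $s\mapsto f_s$ is a linear map to complex polynomials of degree less than $w$, which turns $\nabla_{z\partial_z}-\frac w2$ into differentiation;
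\item[(b)] some $s_0\in\cS$ is regular at $z=0$, with $s_0(0)=\rho\,b$.
\end{enumerate}
\end{enumerate}
Let $\nu_w(Z)$ be the number of anomalous blocks of level $w$.

\begin{proposition}[Root of unity obstruction]\label{prop:criterion}
Let $w\ge 1$.
\begin{enumerate}
\item If $\dim Z\le w$, then $\nu_w(Z)=0$.
\item The number $\nu_w$ is a birational invariant of smooth projective varieties of dimension $w+2$, and it is even for the ruled ones.
\end{enumerate}
\end{proposition}

For $d\ge4$ we show that $\nu_w(X)=1$. Together with the known rationality constructions, this gives a complete classification.

\begin{corollary}\label{cor:classification}
Let $N\ge5$ and let $X\subset\Gr(2,N)$ be a smooth linear section of codimension $c$ and positive dimension. Then $X$ is rational if and only if $c\le N-2$, or $c=N-1$ and $N$ is odd. In all other cases $X$ is not ruled.
\end{corollary}

\begin{table}[htbp]
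\centering
\begin{tabular}{@{}llll@{}}
\toprule
Codimension & $-K_X$ & Smooth sections & Reason\\
\midrule
$c\le N-2$ & $(N-c)H$ & rational & Severi, Roth; see \cite{BCV2}\\
$c=N-1$, $N$ odd & $H$ & rational & \cite{BCV2}\\
$c=N-1$, $N$ even & $H$ & not ruled & Theorem~\ref{thm:main}\\
$c\ge N$ & $(N-c)H$ & not ruled & $p_g>0$\\
\bottomrule
\end{tabular}
\medskip
\caption{Linear sections of $\Gr(2,N)$ for $N\ge5$, with hyperplane class $H$.}
\end{table}

\subsection*{Related work}
Every smooth $V_{14}$ is birational to a smooth cubic threefold, by work going back to Fano (see~\cite{Kuz}), and is therefore irrational by Clemens--Griffiths~\cite{CG72}. The Pfaffian models in higher dimension, and the rationality statements above, are in~\cite{BCV1,BCV2}.

Blocks are a form of the Hodge atoms of Katzarkov--Kontsevich--Pantev--Yu~\cite{KKPY}, whose theory rests on Iritani's blow-up formula~\cite{Iri}. Exponents of the quantum connection are used as obstructions in~\cite{Cai,CCKKM}. Cavenaghi--Katzarkov--Kontsevich~\cite[Chapter~5]{CKK} treat certain fivefolds by studying holomorphic three-forms on the centres, and our proof of Proposition~\ref{prop:criterion} likewise begins with a holomorphic top form. We do not assume the bound on spectral dimension conjectured in~\cite{CKK}. To find the block containing the middle cohomology, we use that products of middle classes are nilpotent. This argument appears in Hertling--Manin--Teleman~\cite{HMT} and, for K\"uchle fourfolds, in Fay~\cite[Section~2]{Fay}.

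The use of $p$-curvature goes back to Katz~\cite{Katz}. It has been applied to quantum connections of monotone symplectic manifolds by Chen~\cite{Chen} and Pomerleano--Seidel~\cite{PS}. A blow-up centre need not be monotone, so we work with quantum K-theory, whose invariants are integers on every variety. What we need about roots of unity comes from the adelic characterization of Givental--Tonita and Givental~\cite{GT,GivX}. The shift operators are studied in~\cite{GT,IMT}. Identities similar to~\eqref{eq:curvature} are known in quasimap theory~\cite{KS,BL}.

\subsection*{Outline}
Section~\ref{sec:blocks} defines blocks and describes their behaviour under blow-ups. Section~\ref{sec:K} recalls quantum K-theory at roots of unity. In Section~\ref{sec:comp} we study the quantum connection of a linear section by Quantum Lefschetz. We prove the criterion in Section~\ref{sec:criterion} and deduce Theorem~\ref{thm:main} in Section~\ref{sec:results}. Section~\ref{sec:pfaffian} treats Pfaffian hypersurfaces.

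We work over $\CC$. Outside Section~\ref{sec:pfaffian}, varieties are smooth and projective. Ruled means birational to a product with $\PP^1$. A class in $H^{2k}$ has degree $k$.

\section{Blocks and Blow-ups}\label{sec:blocks}

\subsection*{The quantum connection}
Let $H_Z$ be the complex span of the rational Hodge classes of $Z$. Choose ample line bundles $L_i$ whose first Chern classes form a basis of its degree-one part, and put $Q^\beta=\prod Q_i^{L_i\cdot\beta}$. Let $t_a$ be linear coordinates on the part of degree at least two. By the dimension axiom, the big quantum product has structure constants in $\CC[t][[Q]]$.

Let $K_Z$ be the algebraic closure of the field generated by the homogeneous elements of this ring. Each $a\in H_Z$ defines a derivation $\partial_a$ of $K_Z$: it is zero for $a=1$, it is $Q_i\partial_{Q_i}$ for $a=c_1(L_i)$, and it is the derivative along $a$ in higher degrees. Put $A_Z=H_Z\otimes K_Z$. The quantum connection on $A_Z[[z]]$ is
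\[
\nabla_a=\partial_a+z^{-1}a\star,\qquad \nabla_{z\partial_z}=z\partial_z-z^{-1}E\star+\mu .
\]
Here $E$ is the Euler vector field and $\mu=\deg-\frac12\dim Z$. The connection is flat and compatible with the pairing $(s,s')=\int_Zs(-z)s'(z)$. We write $M_\tau=\mathrm{id}+O(z^{-1})$ for its fundamental solution at the parameter $\tau$. It intertwines $z\nabla_{c_1(L_i)}$ with $zQ_i\partial_{Q_i}+c_1(L_i)$, and $M_\tau1$ is the $J$-function.

The decomposition of $A_Z$ into local factors lifts uniquely to a $\nabla$-invariant decomposition of $A_Z[[z]]$, and the lift is orthogonal. This is the usual formal splitting by generalized eigenspaces of the polar parts; see~\cite{KKPY}. Let $\cH$ be the summand belonging to a block with residue character $\chi\colon A_Z\to K_Z$. We normalize its connection by replacing $a\star$ and $E\star$ with $a\star-\chi(a)$ and $E\star-\chi(E)$. The result does not depend on the coordinate along $H^0$, which is why we have omitted that coordinate.

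Conditions (A1)--(A3) are unaffected by extending the differential field, or by adding derivations that vanish on $K_Z$. For (A3), note that the tensor product of two differential field extensions of the algebraically closed field $K_Z$ is a differential domain.

\subsection*{The decomposition theorems}
Let $\widetilde W$ be the blow-up of $W$ along a centre $Z$ of codimension $r$. Iritani~\cite[Theorem~1.1]{Iri} constructs, over a common extension of the Novikov rings, an invertible formal change of variables and an isomorphism
\[
\mathrm{QDM}(\widetilde W)\cong\tau^*\mathrm{QDM}(W)\oplus\bigoplus_{j=0}^{r-2}\varsigma_j^*\mathrm{QDM}(Z)
\]
of quantum $D$-modules. It is invertible at $z=0$ and respects the pairings and the connections, including $\nabla_{z\partial_z}$. Iritani--Koto~\cite{IK} identify the quantum $D$-module of a $\PP^{r-1}$-bundle over $Z$ with $r$ copies of that of $Z$ in the same sense. These isomorphisms and changes of variables are equivariant for the Hodge group~\cite[Section~5]{KKPY}; see also~\cite{Gue}. So they restrict to Hodge parameters and preserve the grading of $\bigoplus H^{i,j}$ by $i-j$.

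\begin{lemma}\label{lem:additive}
We have $\nu_w(\widetilde W)=\nu_w(W)+(r-1)\nu_w(Z)$ and $\nu_w(Z\times\PP^1)=2\nu_w(Z)$.
\end{lemma}

\begin{proof}
After subtracting their initial values, the coordinates of $\tau$ and of the $\varsigma_j$ are independent variables. The map of Novikov rings may identify finitely many curve classes $\beta$ of $Z$. However, by the divisor equation $Q^\beta$ always occurs multiplied by $e^{\varsigma_j\cdot\beta}$, and these exponentials are linearly independent over polynomials.

Hence each field $K_{\widetilde W}$, $K_W$, $K_Z$ embeds in the algebraic closure of the common coefficient field, compatibly with derivations. Over that field the isomorphism matches the blocks on the two sides, together with their algebras, normalized connections and actions on cohomology. The projective bundle case is identical.
\end{proof}

\section{Quantum K-theory at Roots of Unity}\label{sec:K}

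Let $K(Z)$ be the lattice of topological $K^0$-classes, modulo torsion, whose Chern character lies in $H_Z$. We identify $K(Z)\otimes\CC$ with $H_Z$ by $\ch$. Choose $\gamma_a\in K(Z)$ forming a basis of the part of degree at least two, and put
\[
\Lambda\ceq\ZZ[[Q,t]],\qquad \Lambda_\CC\ceq\CC[[Q,t]],\qquad \mathbf t\ceq\sum t_a\gamma_a .
\]
The fundamental solution of permutation-equivariant quantum K-theory is
\[
Y(q)\,a=a+\sum_{\beta,n,i}Q^\beta\Bigl\langle a,\frac{\phi_i}{1-q\mathbb L};\mathbf t,\dots,\mathbf t\Bigr\rangle^{S_n}_{0,2+n,\beta}\phi^i .
\]
Here $\{\phi_i\}$ and $\{\phi^i\}$ are dual bases of topological K-theory and $\mathbb L$ is the cotangent line. The bracket is the $S_n$-invariant part of the Euler characteristic on the space of stable maps, twisted by the virtual structure sheaf.

The operator $Y$ is defined by algebraic correspondences, so it commutes with the Hodge group. Its coefficient at each monomial in $Q,t$ is a rational function of $q$, with poles only at roots of unity and with Taylor coefficients at $q=0$ in $\End K(Z)$.

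For a series or operator $B$, let $B^{(m)}$ be obtained by raising all variables $Q_i,t_a$ to the $m$-th power and conjugating by the Adams operation $\Psi^m$. The variable $q$ is left unchanged.

\begin{theorem}[Givental--Tonita, Givental {\cite{GT,GivX}}]\label{thm:adelic}
The Laurent expansions of $Y$ at $q=1$ and at a primitive $m$-th root of unity $\zeta\ne1$ have the form
\[
Y(e^{-z})=\Delta_1\,M_\tau\,R_1,\qquad Y(q)=\Delta_\zeta\,Y^{(m)}(q^{m^2})\,R_\zeta .
\]
Here $R_1$ and $R_\zeta$ are invertible matrices over $\Lambda_\CC[[z]]$ and $\Lambda_\CC[[q-\zeta]]$, and $\tau\in H_Z\otimes\Lambda_\CC$. The operators $\Delta_1,\Delta_\zeta$ are multiplications by invertible characteristic classes with Laurent series coefficients, independent of $Q$ and $t$.
\end{theorem}

This is the adelic characterization of the $J$-function, differentiated with respect to the non-permuted input. The columns of $Y$ span a tangent space of the K-theoretic cone. Its localization at $1$ is $\Delta_1$ times a tangent space of the cohomological cone, and its localization at $\zeta$ is $\Delta_\zeta$ times the Adams transform of its localization at $1$. The tangent space determines $\tau$, which is therefore fixed by the Hodge group.

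Modulo $(Q)+(t)^2$ we have $Y=1+\mathbf t/(1-q)$, so $\tau\equiv\tau^\circ+\ch\mathbf t$ for a constant class $\tau^\circ$ of positive degree. Thus evaluation at $\tau$ embeds $\CC[t][[Q]]$ in $\Lambda_\CC$, with invertible Jacobian in the directions of positive degree. In particular, we may compute the blocks of $Z$ at $\tau$.

Choose positive integers $k_i,k_a$ and put
\[
\partial\ceq\sum k_iQ_i\partial_{Q_i}+\sum k_at_a\partial_{t_a},\qquad L\ceq\bigotimes L_i^{k_i},\qquad D\ceq c_1(L)+\partial\tau .
\]
The quantum connection along $\partial$ is $\nabla_\partial=\partial+z^{-1}D\star$. The \emph{shift operator} is
\[
\cA\ceq Y^{-1}\circ L^{-1}q^\partial\circ Y=A(q)\,q^\partial .
\]
We write $\cA^m=A_m(q)\,q^{m\partial}$.

\begin{lemma}\label{lem:shift}
The entries of $A(q)$ lie in $\ZZ[q][[Q,t]]$. With $q=e^{-z}$ we have
\begin{equation}\label{eq:exp}
\cA=R_1^{-1}\circ\exp(-z\nabla_\partial)\circ R_1 .
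\end{equation}
For a primitive $m$-th root of unity $\zeta\neq1$ we have
\begin{equation}\label{eq:curvature}
A_m(\zeta)=R_\zeta(\zeta)^{-1}A(1)^{(m)}R_\zeta(\zeta).
\end{equation}
\end{lemma}

\begin{proof}
Equation~\eqref{eq:exp} follows from $L^{-1}q^\partial=\exp(-z\partial-c_1(L))$ and the intertwining property of $M_\tau$.

Near $\zeta$ put $q=\zeta e^{-z/m^2}$, so that $q^{m^2}=e^{-z}$. On series in the $m$-th powers of the variables, $L^{-1}q^\partial$ is the Adams transform of $\exp(-(z\partial+c_1(L))/m)$. Hence
\[
A(q)=R_\zeta^{-1}\,B^{(m)}\,q^\partial(R_\zeta),
\]
where $B$ is the matrix of $R_1^{-1}\circ\exp(-z\nabla_\partial/m)\circ R_1$. This is regular at $\zeta$. Taking the $m$-th power of the operator and setting $q=\zeta$ gives~\eqref{eq:curvature}, because $\zeta^{m\partial}=\mathrm{id}$.

Each coefficient of $A(q)$ is now a rational function without finite poles whose Taylor series at $0$ is integral. It is therefore an integral polynomial.
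\end{proof}

\section{Quantum Cohomology of Linear Sections}\label{sec:comp}

In this section $X$ is as in Theorem~\ref{thm:main}, with $d\ge4$. We put
\[
N=2d,\qquad c=2d-1,\qquad n=\dim X=2d-3,\qquad w=2d-5 .
\]

\subsection{Quantum Lefschetz}
Let $x_1,x_2$ be the Chern roots of the dual tautological bundle, and put $H=x_1+x_2$ and $\sigma=x_1x_2$. By the Lefschetz theorems, $H^{\mathrm{even}}(X)=H_X$ is a quotient of $\CC[H,\sigma]$, and $H^{\mathrm{odd}}(X)=H^n(X)$. Choose monomials $T_a$ of degree at least two, one of them $\sigma$, which together with $1$ and $H$ form a basis of $H_X$. Put $T=\sum t_aT_a$. For a symmetric polynomial $P$, possibly involving $z$, define
\[
I_P=\sum_{d_1,d_2\ge0}P(y)\,e^{T(y)/z}\,\frac{y_1-y_2}{x_1-x_2}\,C_{d_1,d_2},\qquad
C_{d_1,d_2}=\frac{(-Q)^{d_1+d_2}\prod_{k=1}^{d_1+d_2}(H+kz)^c}{\prod_{i=1}^2\prod_{k=1}^{d_i}(x_i+kz)^N},
\]
where $y_i=x_i+d_iz$ and $x_i^N=0$.

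The series $I_1$ is the big $I$-function of $\Gr(2,N)$ twisted by $\cO(1)^{\oplus c}$. Up to the usual normalization it lies on the twisted Givental cone~\cite{CFK,Webb}, so its restriction lies on the cone of $X$~\cite[Theorem~1.1]{Coa}. This holds for any symmetric $T$, and $I_P$ is $z$ times the derivative of $I_1$ in the direction $P$. Hence there are a mirror map $\tau$ and sections $\Phi_t(P)$ with $I_P=M_\tau\Phi_t(P)$. They satisfy
\begin{equation}\label{eq:Phi}
z\nabla_{Q\partial_Q}\Phi_t(P)=\Phi_t(HP),\qquad z\nabla_{\partial_{t_a}}\Phi_t(P)=\Phi_t(T_aP).
\end{equation}

Everything is homogeneous for $\deg Q=\deg z=1$ and $\deg t_a=1-\deg T_a$, so $\Phi_t(P)\in H_X[Q,z][[t]]$. At $Q=0$ we have $\tau=T$ and $\Phi_t(P)=P|_X$. Consequently the $\Phi_t(P)$ generate the quantum $D$-module, and the mirror map is an invertible change of the variables $(Q,t)$ together with a shift along $H^0$. Write $\Phi=\Phi_0$; then $\Phi(1)=1$.

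For a polynomial $g$, put $\langle g\rangle=(g(x_1,x_2)-g(x_2,x_1))/(x_1-x_2)$.

\begin{lemma}\label{lem:relations}
For $g\in\CC[x_1,x_2,z]$ we have
\begin{equation}\label{eq:bethe}
\Phi\bigl(\langle x_1^Ng\rangle\bigr)=-Q\,\Phi\bigl((H+z)^c\langle g(x_1+z,x_2)\rangle\bigr).
\end{equation}
If $\langle x_1^Ng\rangle=H^lP$ with $l\le c$, then moreover
\begin{equation}\label{eq:divided}
\Phi(P)=-Q\,\Phi\bigl((H+z)^{c-l}\langle g(x_1+z,x_2)\rangle\bigr).
\end{equation}
\end{lemma}

\begin{proof}
We have $y_1^NC_{d_1,d_2}=-Q(y_1+y_2)^cC_{d_1-1,d_2}$, where $C_{-1,d_2}=0$. Multiply by $g(y)$, sum, and antisymmetrize. This gives~\eqref{eq:bethe}.

Let $s$ be the difference of the two sides of~\eqref{eq:divided}. Then $(z\nabla_{Q\partial_Q})^ls=0$ by~\eqref{eq:Phi} and~\eqref{eq:bethe}. The class $H^cP$ vanishes on the Grassmannian, so $P|_X=0$ by Poincar\'e duality. Thus $s$ vanishes at $Q=0$. Since $kz+H$ is injective on $H_X[z]$ for $k>0$, the section $s$ cannot have a lowest term in $Q$. Hence $s=0$.
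\end{proof}

\subsection{The small quantum ring}
By~\eqref{eq:Phi}, the map $P\mapsto\Phi(P)|_{z=0}$ is a surjective ring homomorphism onto the even small quantum ring over $\CC[Q^{\pm1}]$. In the next statement and its proof we write $P$ for its image.

\begin{proposition}\label{prop:small}
The even small quantum ring is the product of $d-1$ copies of $\CC[Q^{\pm1}]$ and one factor on which $H$ and $\sigma$ are nilpotent. If $e$ is the idempotent of that factor, then $\int_XH^w\star e$ is a nonzero multiple of $Q^{-2}$.
\end{proposition}

\begin{proof}
Let $h_k$ denote the complete symmetric polynomials. Taking $g=1$ and $g=x_1$ in~\eqref{eq:bethe} gives $h_{N-1}=0$ and $h_N=-QH^c$. Up to a nonzero constant,
\[
h_{N-1}=H\prod_{j=1}^{d-1}(\sigma-\kappa_jH^2),\qquad \kappa_j=(2\cos(j\pi/N))^{-2},
\]
and $h_N\equiv(-\sigma)^d$ modulo $H$. So $\sigma$ is nilpotent on the factor where $H$ is. The complementary factor is split, and its characters are among
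\[
\chi_j(H)=u_j\ceq(-1)^{j+1}\kappa_j^{-d}Q,\qquad\chi_j(\sigma)=\kappa_ju_j^2 .
\]
Thus $\int_XP=\int_XP\star e+\sum_j\varepsilon_j\chi_j(P)$ for certain $\varepsilon_j$, where $\varepsilon_j=0$ if $\chi_j$ does not occur.

Let $J$ be the space of symmetric forms of degree $n$, which has dimension $d-1$. We claim that $J\star e=0$. Consider the forms $g$ of degree $2d-2$ for which $H^{2d+1}$ divides $\langle x_1^Ng\rangle$. This polynomial has odd degree, so divisibility imposes at most $d$ conditions, and these $g$ form a space of dimension at least $d-1$. On this space $g\mapsto\langle g\rangle\in J$ is injective. Indeed, for symmetric $g$ we have $\langle x_1^Ng\rangle=gh_{N-1}$, which forces $H^{2d}\mid g$ and so $g=0$. The map is therefore onto $J$. Now~\eqref{eq:divided} with $l=c$ gives $QJ\subset HJ$ in the quantum ring, and the claim follows because $H\star e$ is nilpotent.

In degree $n$ the integral is the classical one. For $0\le a\le d-2$, the number $\int_XH^{n-2a}\sigma^a$ is the degree of $\Gr(2,N-a)$, a Catalan number. Counting closed walks on a path with $N-1$ vertices expresses it as
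\[
\sum_{j=1}^{d-1}m_j\kappa_j^a,\qquad m_j=\frac4N\sin^2(j\pi/N)\,\kappa_j^{2-N}>0 .
\]
The $\kappa_j$ are distinct, so the claim gives $\varepsilon_ju_j^n=m_j$. In particular every $\chi_j$ occurs. Finally $\int_XH^w=0$ for degree reasons, so $\int_XH^w\star e=-\sum_jm_ju_j^{-2}$. This is a negative multiple of $Q^{-2}$.
\end{proof}

\subsection{Formal solutions}
Let $\cH_0$ be the summand of the quantum $D$-module at $t=0$, over $\CC[Q^{\pm1}][[z]]$, which belongs to $e$. In this subsection $\Phi(P)$ denotes the component in $\cH_0$. Define \emph{weights} by
\[
\wt H=\wt z=1,\qquad\wt\sigma=2-\tfrac1d,\qquad \wt Q=0 .
\]
Apply~\eqref{eq:bethe} to $g=x_1\sigma^a$ and to $g=(x_1-x_2-z)^{2a+2}$. In the second case the right-hand side vanishes. For $a\ge0$ we obtain
\begin{align}
\Phi(\sigma^{a+d}+\cdots)&=\pm Q\,\Phi\bigl((H+z)^c(\sigma^a+\cdots)\bigr),\label{eq:R1}\\
\Phi\bigl((dH-(a+1)z)\,\sigma^{a+d}+\cdots\bigr)&=0.\label{eq:R2}
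\end{align}
The dots stand for terms of the same degree with a lower power of $\sigma$, and so of larger weight. To check the leading term of~\eqref{eq:R2}, put $x=(x_1-x_2)/2$, so that $x^2=H^2/4-\sigma$, and take the part of $(x+H/2)^N(2x-z)^{2a+2}$ that is odd in $x$. By~\eqref{eq:Phi}, both relations may be differentiated to insert further powers of $H$.

\begin{lemma}\label{lem:regular}
There is a constant $r_1$ such that $\Phi(P)$ has $z$-adic order at least $\wt P-r_1$ for every monomial $P$.
\end{lemma}

\begin{proof}
For $r\in\frac1d\ZZ$, let $F^r\subset\cH_0$ be the submodule generated by the elements $\Phi(z^iH^j\sigma^a)$ of weight at least $r$. By~\eqref{eq:R1} and induction on $a$, those with $a<d$ suffice. Since $z\nabla_{Q\partial_Q}$ is nilpotent modulo $z$, it follows that $F^r$ tends to zero $z$-adically.

Suppose that $H^j\sigma^a$ has weight $r$ and that $j>c$. Modulo $zF^{r-1}+F^{r+1/d}$, relations~\eqref{eq:R1} and~\eqref{eq:R2} give
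\[
Q\,\Phi(H^j\sigma^a)\equiv\pm\Phi(H^{j-c}\sigma^{a+d})\equiv0 .
\]
So $F^r\subset zF^{r-1}+F^{r+1/d}$ for all large $r$. Iterating gives $F^r=zF^{r-1}$ for all large $r$, which implies the lemma.
\end{proof}

The lemma shows that the elements $\nabla_{Q\partial_Q}^j\Phi(P)=z^{-j}\Phi(H^jP)$ have poles of bounded order as $j$ varies. So the degree-zero part of $\cH_0[z^{-1}]$ is a regular singular connection over $\CC((z/Q))$. Put $\ell=\log Q$. There is then a basis of horizontal functionals $\varphi$ of the form
\begin{equation}\label{eq:solution}
\varphi(\Phi(P))=z^{\deg P-k_0}\sum_{k\in k_0+\ZZ}(z/Q)^k\varphi_k(P),\qquad\varphi_k(P)\in\CC[\ell],
\end{equation}
for homogeneous $P$. Here $0<\operatorname{Re}k_0\le1$ and the sum is a Laurent series. We call any horizontal functional of this form a \emph{solution}, and put $\varphi_k=0$ for $k\notin k_0+\ZZ$. Solutions are preserved by $\partial_\ell$, and horizontality says that
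\[
\varphi_k(HP)=(\partial_\ell-k)\varphi_k(P).
\]

\begin{proposition}\label{prop:solutions}
Put $\alpha_0=1-\frac1d$.
\begin{enumerate}
\item If $\varphi_k(H^j\sigma^a)\ne0$ for a solution $\varphi$, then $k\in\frac1d\ZZ$ and $k+\frac ad\ge\alpha_0$.
\item For every solution, $\varphi_1(1)$ has degree less than $w-1$.
\item There is a solution with $\varphi_{\alpha_0}(1)=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We may assume $j=0$. By Lemma~\ref{lem:regular}, we can choose $(k,a)$ with $\varphi_k(\sigma^a)\ne0$ and with $\operatorname{Re}k+a/d$ minimal. It suffices to treat this pair, and there is nothing to prove if $k=1$. Suppose that $k\ne1$. Take the coefficient of $Q^{1-k}$ in~\eqref{eq:R1}. The omitted terms vanish by minimality, so
\[
\varphi_{k-1}(\sigma^{a+d})=\pm(\partial_\ell-k+1)^c\varphi_k(\sigma^a)\ne0 .
\]
In the same way, \eqref{eq:R2} shows that this polynomial is killed by $d(\partial_\ell-k+1)-(a+1)$. Hence $d(1-k)=a+1$, that is, $k+a/d=\alpha_0$.

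(2) With $x=(x_1-x_2)/2$ and $h=H/2$, put
\[
g=x^2-Nxh+\tfrac13(N^2-1)h^2 .
\]
The coefficients of $h$ and $h^3$ in $(x+h)^Ng$ vanish. As $N$ is even, this means that $\langle x_1^Ng\rangle=H^5P$, where $\deg P=2d-4$. Also $\langle g(x_1+z,x_2)\rangle=z-d(H+z)$. By~(1) we have $\varphi_0(P)=0$. The coefficient of $Q^0$ in~\eqref{eq:divided} therefore gives
\[
\partial_\ell^{\,c-5}(1-d\,\partial_\ell)\,\varphi_1(1)=0,
\]
and $c-5=w-1$.

(3) After applying $\partial_\ell$ and rescaling, it is enough to find a solution with $\varphi_{\alpha_0}(1)\ne0$. Suppose that there is none. By~(1), the value of any solution on $\Phi(1)$ then involves only powers $Q^{-k}$ with $k\ge1$. By~(2), its value on $\Phi((H+z)^w)$ involves only powers with $k>1$.

In a horizontal basis the matrix of the pairing is independent of $Q$. So the pairing of $\Phi(1)$ with $\Phi((H+z)^w)$ has no term in $Q^{-2}$. But its value at $z=0$ is $\int_XH^w\star e$, contrary to Proposition~\ref{prop:small}.
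\end{proof}

\section{The Rationality Criterion}\label{sec:criterion}

Suppose that $Z$ has dimension at most $w$ and has an anomalous block of level $w$. We first identify this block, then compute a $p$-curvature on it, and finally derive a contradiction.

\subsection{The point class}
By (A1), $\dim Z=w$ and $H^{w,0}(Z)\ne0$. So $Z$ is not uniruled, and the genus-zero stable maps of any class $\beta\ne0$ lie in a proper closed subset of $Z$. The point class restricts to zero on that subset. So do the classes of type $(w,0)$, since $F^w$ vanishes on the cohomology of a variety of dimension less than $w$. Hence
\[
a\star\pt=a_0\,\pt,\qquad a\star\omega=a_0\,\omega\qquad(a\in H_Z,\ \omega\in H^{w,0}(Z)),
\]
where $a_0$ is the component of $a$ in $H^0$.

Our block is therefore the one with character $\chi(a)=a_0$. It is a local Frobenius algebra whose socle is spanned by $\pt$. The section $\pt$ is horizontal, and $\nabla_{z\partial_z}\pt=\frac w2\pt$.

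Let $C\subset\Omega$ be the field of constants, and extend $\cS$ and the map $s\mapsto f_s$ linearly over $C$.

\begin{lemma}\label{lem:point}
We may take $b=\pt$ in (A3). There is $s_1\in\cS_{w/2}$ whose component in $H^0$ is $z^w$.
\end{lemma}

\begin{proof}
The section $\pt$ lies in $\cS\otimes_CC((z))$ and is an eigenvector with eigenvalue $w/2$. By the condition on eigenvalues it lies in $\cS_{w/2}$. Then $f_{\pt}'=0$, so $b$ is a constant multiple of $\pt$.

The pairing of generalized eigenvectors in $\cS$ with eigenvalues $\lambda,\lambda'$ is an element of $C((z))$ killed by a power of $z\partial_z-\lambda-\lambda'$. So it is a constant times $z^{\lambda+\lambda'}$, and vanishes unless $\lambda+\lambda'\in\ZZ$. By nondegeneracy, some generalized eigenvector pairs nontrivially with $\pt$. It lies in $\cS_{w/2}$, and we rescale it to get $s_1$.
\end{proof}

We now use the notation of Section~\ref{sec:K}. Let $\Pi$ be multiplication by $\cO_{\pt}$, so that $\Pi(a)=\rk(a)\,\cO_{\pt}$. No rational curve passes through a very general point, and $\mathbf t$ has rank zero. Hence $Y\Pi=\Pi Y=\Pi$. Similarly $M_\tau\Pi=\Pi M_\tau=e^{\tau_0/z}\Pi$. Theorem~\ref{thm:adelic} now shows that all the $R_\zeta$ commute with $\Pi$. Since $R_1$ is regular and invertible, it also shows that $\tau_0=0$ and that $R_1\Pi=\delta\,\Pi$ for some $\delta\in\CC[[z]]^\times$.

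Let $k$ be maximal with $\fm^k\ne0$. By (A2), $k\ge w$, and $\fm^k$ is spanned by $\pt$. As the integers $k_i,k_a$ vary, the classes $D$ span the positive-degree part of $H_Z$. We fix these integers so that $(e\star D)^k\ne0$ and $D$ is invertible on every other block. Both conditions hold for a general choice.

By~\eqref{eq:exp}, $A(1)$ is conjugate to $\exp(-D\star)$ by a matrix commuting with $\Pi$. Its characteristic polynomial is thus $(x-1)^mG(x)$, where $m=\dim A$, $G\in\Lambda[x]$ and $G(1)\ne0$. Moreover
\[
(A(1)-1)^k\,G(A(1))=\gamma\,\Pi\qquad\text{for some }0\ne\gamma\in\Lambda .
\]
Let $p$ be a prime and $\zeta$ a primitive $p$-th root of unity. Since $\Psi^p\cO_{\pt}=p^w\cO_{\pt}$, equation~\eqref{eq:curvature} gives
\begin{equation}\label{eq:key}
(A_p(\zeta)-1)^k\,G^{(p)}(A_p(\zeta))=p^w\gamma^{(p)}\,\Pi .
\end{equation}

\subsection{The \texorpdfstring{$p$}{p}-curvature}
Put $F=\Frac\Lambda$ and $\epsilon=q-1$. The generalized $1$-eigenspace of $A(1)$ lifts uniquely to an $\cA$-stable summand $\cK$ of $K(Z)\otimes F[[\epsilon]]$. On $\cK[\epsilon^{-1}]$ the operator $\nabla^K=\log\cA/\log q$ is a connection along $\partial$. After extension of scalars, $\delta^{-1}R_1$ identifies $(\cK,\nabla^K)$ with $(\cH,\nabla_\partial)$. It takes $\cO_{\pt}$ to $\pt$, and the rank to the component in $H^0$. We enlarge $\Omega$ so that it contains $\Lambda_\CC$. Define
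\[
\cL\ceq\{s\in\cK:(\nabla^K)^js\in\cK\text{ for all }j\ge0\}.
\]
Because there is a horizontal basis over $\Omega((z))$, the powers of $\nabla^K$ have poles of bounded order. So $\cL$ has full rank $m$. It is dual to the lattice $\sum_j(\nabla^K)^j\cK^\vee$, so its formation commutes with field extension. In particular, every horizontal section that is regular at $z=0$ lies in $\cL\otimes\Omega[[\epsilon]]$.

Choose a basis of $\cL$, written as the columns of a matrix $\lambda$. Write
\begin{equation}\label{eq:lattice}
\cA\lambda=\lambda(1+\epsilon\Gamma),\qquad\cO_{\pt}=\lambda v,\qquad\rk\circ\,\lambda=\epsilon^or,\qquad W\lambda=\epsilon^j\,\mathrm{id}.
\end{equation}
Here $\Gamma,v,r,W$ are matrices over $F[[\epsilon]]$, and $o,j\ge0$ are integers. We denote values at $\epsilon=0$ by a subscript $0$, and choose $o$ so that $r_0\ne0$. We have $v_0\ne0$, and the induced connection on $\cL/\epsilon\cL$ is $\partial+\Gamma_0$. The section $s_1$ of Lemma~\ref{lem:point} shows that $o\le w$.

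For large $p$ these data reduce to $F_p\ceq\Frac\mathbb F_p[[Q,t]]$, where $\partial^p=\partial$. The \emph{$p$-curvature} is the matrix
\[
\psi\ceq(\partial+\Gamma_0)^p-(\partial+\Gamma_0)\in\End(F_p^m).
\]

\begin{proposition}\label{prop:pcurvature}
We have $k=o=w$. For all large $p$, the matrix $\psi^w$ is a nonzero multiple of $v_0r_0$, and $\psi^{w+1}=0$.
\end{proposition}

\begin{proof}
Put $J=j+o+2$. Choose $0\ne h\in\Lambda$ such that the matrices in~\eqref{eq:lattice} have entries in $\Lambda[1/h]$ modulo $\epsilon^J$. Take $p$ so large that $h$, $\gamma$, $G(1)$, $v_0$ and $r_0$ are nonzero modulo $p$.

Let $\pi=\zeta-1$, and let $O$ be the localization of $\Lambda[\zeta]$ at $(\pi)$. This is a discrete valuation ring with residue field $F_p$. Its automorphism $\zeta^\partial$ is congruent to $1+\pi\partial$ modulo $\pi^2$. By Lemma~\ref{lem:shift}, the operator $\cA_\zeta=A(\zeta)\zeta^\partial$ acts on $K(Z)\otimes O$, and $\cA_\zeta^p=A_p(\zeta)$.

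By~\eqref{eq:curvature}, the characteristic polynomial of $A_p(\zeta)$ is $(x-1)^mG^{(p)}(x)$, and $G^{(p)}(1)$ is a unit of $O$. Both factors are fixed by $\zeta^\partial$. They therefore define an $\cA_\zeta$-stable decomposition $K(Z)\otimes O=V\oplus V'$, with $V$ of rank $m$ and $\cA_\zeta-1$ bijective on $V'$. We have $\cO_{\pt}\in V$.

Truncate the matrices in~\eqref{eq:lattice} and substitute $\epsilon=\pi$. The four identities then hold modulo $\pi^J$. The component $\lambda'$ of $\lambda$ in $V'$ satisfies $(\cA_\zeta-1)\lambda'\equiv\pi\lambda'\Gamma$, so $\lambda'\equiv0$ modulo $\pi^J$. We may thus replace $\lambda$ by its component in $V$. By the fourth identity, it is a basis of a lattice $\cL_p$ with $\pi^jV\subset\cL_p\subset V$. By the first, $\cA_\zeta=1+\pi U$, where $U$ is a $\ZZ[\zeta]$-linear operator on $\cL_p$ reducing to $\partial+\Gamma_0$. By the second and third, $\Pi=\pi^o(v_0r_0+O(\pi))$ on $\cL_p$.

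Since $p\equiv-\pi^{p-1}$ modulo $\pi^p$, on $\cL_p$ we have
\[
A_p(\zeta)-1=(1+\pi U)^p-1=\pi^p\bigl(U^p-U+O(\pi)\bigr)=\pi^p\bigl(\psi+O(\pi)\bigr).
\]
Substituting in~\eqref{eq:key} gives
\[
\pi^{pk}\bigl(\psi^k+O(\pi)\bigr)=u\,\pi^{(p-1)w+o}\bigl(v_0r_0+O(\pi)\bigr)
\]
for a unit $u\in O$. Hence $pk\le(p-1)w+o$. As $o\le w\le k$, we get $k=o=w$, and then $\psi^w=u\,v_0r_0$ over $F_p$. Finally $v_0$ is horizontal, so $\psi v_0=0$ and $\psi^{w+1}=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
(1) We continue with the notation above. For a horizontal section $s$ that is regular at $z=0$, let $\bar s\in\Omega^m$ be its coordinate vector in $\cL/\epsilon\cL$. Then $(\partial+\Gamma_0)\bar s=0$. Choose an $F$-linear form on $\cK/\epsilon\cK$ with value $1$ on $\cO_{\pt}$, and let $\eta$ be its pullback to $\cL/\epsilon\cL$. By (A3), Lemma~\ref{lem:point} and the equality $o=w$,
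\[
\eta(\bar s_0)=\rho,\qquad\eta(\bar s_1)=f(\ell),\qquad r_0\bar s_1\ne0,
\]
where $f=f_{s_1}\in C[x]$ has degree less than $w$.

If $f$ is not constant, then $\ell$ is a constant linear combination of $f(\ell)$ and its derivatives. In that case (A3) gives $s_2\in\cS_{w/2}$ with $\eta(\bar s_2)=\ell$.

We now reduce these vectors modulo $p$. Enlarge $h$ so that $\eta$ is defined over $\Lambda[1/h]$. Let $B\subset\Omega$ be generated over $\Lambda[1/h]$ by the entries of the $\bar s_i$, the coefficients of $f$, the elements $\alpha^{\pm1}$, and the inverses of $\rho$ and $r_0\bar s_1$. This ring is stable under $\partial$. By generic smoothness, after inverting one more element it is smooth over $\Lambda$. For all large $p$, the algebra $B\otimes_\Lambda F_p$ is then nonzero and smooth over $F_p$, so it is a product of domains. Let $B_p$ be one of them. It inherits the derivation $\partial$.

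Put $\xi=\partial^p-\partial$. This is a derivation of $B_p$ which commutes with $\partial$ and vanishes on $F_p$. On $B_p^m$ we have $(\partial+\Gamma_0)^p-(\partial+\Gamma_0)=\xi+\psi$, so $\xi\bar s_i=-\psi\bar s_i$. Proposition~\ref{prop:pcurvature} gives
\begin{equation}\label{eq:xi}
\xi^wf(\ell)\ne0,\qquad\xi^{w+1}\eta(\bar s_i)=0 .
\end{equation}
In particular $f$ is not constant, so both $\rho$ and $\ell$ are killed by $\xi^{w+1}$.

For nonzero $y\in B_p$ killed by $\xi^{w+1}$, let $\deg y$ be the largest $i$ with $\xi^iy\ne0$. If $p>2w$, the Leibniz rule shows that the product of two such elements has degree equal to the sum of their degrees. Now $\partial\rho=\alpha\rho\,\partial\ell$, and $\partial$ does not increase degrees. It follows that $\xi\partial\ell=0$, and so
\[
\xi^2\ell=(\partial^{p-1}-1)\,\xi\partial\ell=0 .
\]
Since $\deg f<w$ and the coefficients of $f$ are killed by $\xi$, we get $\xi^wf(\ell)=0$. This contradicts~\eqref{eq:xi}.

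(2) By weak factorization~\cite{AKMW}, birational varieties of dimension $w+2$ are connected by blow-ups and blow-downs along centres of dimension at most $w$. The assertions follow from~(1) and Lemma~\ref{lem:additive}.
\end{proof}

\section{Irrationality of Linear Sections}\label{sec:results}

We return to the notation of Section~\ref{sec:comp}.

\begin{lemma}\label{lem:hodge}
We have $H^{n-1,1}(X)\ne0$.
\end{lemma}

\begin{proof}
Write $G=\Gr(2,N)$. Since $K_X=\cO_X(-1)$, the group in question is $H^1(T_X(-1))$. By the sequence
\[
0\to T_X(-1)\to T_G(-1)|_X\to\cO_X^{\oplus c}\to0,
\]
it suffices to show that $T_G(-1)|_X$ has no sections. By the Koszul resolution, it suffices to show that $H^i(G,T_G(-1-i))=0$ for $0\le i\le N-1$.

Let $S$ be the tautological bundle. Then $T_G(-1)$ is the cokernel of $S\otimes S\to S^{\oplus N}$. For $i=0,1$, both $S(-i)$ and $(S\otimes S)(-i)$ are acyclic by Bott's theorem. For $i\ge2$ the group is dual to $H^{2N-4-i}(\Omega^1_G(1+i-N))$. This vanishes by Akizuki--Nakano if $i\le N-2$. For $i=N-1$ it is $H^{1,N-3}(G)=0$.
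\end{proof}

\begin{proposition}\label{prop:one}
For $d\ge4$ we have $\nu_w(X)=1$.
\end{proposition}

\begin{proof}
The decomposition of Proposition~\ref{prop:small} extends over $\CC[Q^{\pm1}][[t]]$. Let $A$ and $\cH$ be the factors that extend those belonging to $e$. The remaining $d-1$ factors have rank one.

The product of two odd classes has square zero, so it vanishes in a factor of rank one. Since $(v,v')=(v\star v',1)$ and the pairing is nondegenerate, such a factor acts by zero on odd cohomology. As $w$ is odd, none of these factors satisfies (A1). By Lemma~\ref{lem:hodge}, $A$ does. It remains to prove that $A$ is local and satisfies (A2) and (A3).

Let $\varphi$ be a solution as in~\eqref{eq:solution}. By~\eqref{eq:Phi}, its horizontal extension in the variables $t$ is given by
\[
\widetilde\varphi(\Phi_t(P))=\varphi\bigl(\Phi(Pe^{T/z})\bigr).
\]
Each $T_a$ has weight at least $2-\frac1d$. Proposition~\ref{prop:solutions}(1) therefore shows that, for a monomial $P$, the terms of order $i$ in $t$ have $z$-adic order at least
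\begin{equation}\label{eq:order}
\wt P+i\bigl(1-\tfrac1d\bigr)+\alpha_0-k_0 .
\end{equation}
This is bounded below. So the $\widetilde\varphi$ take values in $\Omega((z))$, where $\Omega$ is the algebraic closure of $\Frac\CC[Q^{\pm1/d},\ell][[t]]$.

Using the pairing, we obtain a horizontal basis of $\cH\otimes\Omega((z))$; let $\cS$ be its span. The existence of such a basis forces $z\nabla_{Q\partial_Q}$ and all $z\nabla_{\partial_{t_a}}$ to be nilpotent modulo $z$. The corresponding classes and the unit span $A$. Hence $A$ is local at the generic point, and its connection is already normalized. By Proposition~\ref{prop:small}, the class corresponding to $Q\partial_Q$ has nonzero $w$-th power at $t=0$. This proves (A2).

By homogeneity, $\nabla_{z\partial_z}$ acts on the section dual to $\widetilde\varphi$ as $\frac n2-k_0+\partial_\ell$. The eigenvalue lies in $\frac w2+\ZZ$ only when $k_0=1$, and then it equals $\frac w2$. For $k_0=1$ and for $k_0=\alpha_0$, the bound~\eqref{eq:order} is greater than $-1$, and it is positive unless $P=1$ and $i=0$. Orders are integers, so in these two cases $\widetilde\varphi$ is regular at $z=0$, with
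\[
\widetilde\varphi(\Phi_t(P))\big|_{z=0}=P(0)\,Q^{-k_0}\varphi_{k_0}(1).
\]
Define $b\in A\otimes\Omega$ by $(b,\Phi_t(P))|_{z=0}=P(0)\,Q^{-1}$. It exists by the case $k_0=\alpha_0$ and Proposition~\ref{prop:solutions}(3). Put $\rho=Q^{1/d}$. Then parts (2) and (3) of Proposition~\ref{prop:solutions} give (a) and (b) of (A3), with $f_s=\varphi_1(1)$ and $\alpha=1/d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $d\ge4$, the variety $X$ has dimension $w+2$ and $\nu_w(X)=1$ is odd. By Proposition~\ref{prop:criterion}, it is not ruled. For $d=3$ it is irrational~\cite{CG72,Kuz}, and a rationally connected threefold that is ruled is rational.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classification}]
If $c\le N-2$, or if $c=N-1$ and $N$ is odd, the general section is rational~\cite{BCV2}. Rationality specializes in smooth projective families~\cite{KT}, so every smooth section is rational. If $c\ge N$, then $K_X$ is effective and $X$ is not ruled. The remaining case is Theorem~\ref{thm:main}.
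\end{proof}

\section{Applications to Pfaffian Hypersurfaces}\label{sec:pfaffian}

A Pfaffian hypersurface of degree $d$ in $\PP^m$ is the zero locus of the Pfaffian of a skew-symmetric $2d\times2d$ matrix of linear forms. The general one is rational for $m\ge2d-1$ by~\cite{BCV2}. This bound is sharp, on a Zariski open set of matrices.

\begin{corollary}
For $d\ge3$, the general Pfaffian hypersurface of degree $d$ in $\PP^{2d-2}$ is not ruled. In particular, there are such hypersurfaces defined over $\QQ$ that are irrational over $\CC$.
\end{corollary}

\begin{proof}
The matrix is a $(2d-1)$-dimensional space of skew forms on $\CC^{2d}$. For a general matrix, these forms cut out a smooth section $X\subset\Gr(2,2d)$ of codimension $2d-1$, and the hypersurface is birational to $X$ by~\cite[Theorem~9]{BCV1}. Now apply Theorem~\ref{thm:main}. The last assertion holds because matrices with rational coefficients are Zariski dense.
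\end{proof}

\end{document}
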